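\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\pt{\mathrm{pt}}
\def\Int{\operatorname{int}}
\newcommand\Wh{\mathit{Wh}}
\newcommand\CH{\mathit{CH}}
\numberwithin{equation}{section}

\title{Stein structures and $1$-handles on punctured $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed simply connected topological $4$-manifold, smoothable or not, is the one-point compactification of a Stein surface. In particular, the punctured $E_8$-manifold has an infinite Kirby diagram with no $3$-handles. We also show that every such punctured manifold other than $\R^4$ has a Stein smoothing all of whose handle decompositions have infinitely many $1$-handles. Thus geometric simple connectivity depends on the smooth structure, and the open analogue of Problem 4.18 in Kirby's list has a negative answer, already for punctured $\CP^2$. The obstruction comes from Heegaard Floer homology, and it also shows that the $1$-handles of the simplest Casson handle cannot be removed.
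\end{abstract}

\maketitle

\section{Introduction}

Few exotic open $4$-manifolds can be drawn. The slice $\R^4$'s distinguished by Eli, Hom and Lidman \cite{EHL} are an exception. Each has an infinite Kirby diagram in which every stage adds a $1$-handle and a $2$-handle, and this is what makes their end Floer homology computable. Such diagrams raise two basic questions. Which open $4$-manifolds can be built from handles of index at most two? When the manifold is simply connected, are the infinitely many $1$-handles really necessary? For closed simply connected smooth $4$-manifolds, the elimination of $1$- or $3$-handles is Problem 4.18 of \cite{Kirby}.

We study both questions for the manifolds closest to $\R^4$, namely the punctured closed simply connected topological $4$-manifolds. For the first question there is no topological obstruction at all.

\begin{theorem}\label{thm:stein}
Let $X$ be any closed, oriented, simply connected topological $4$-manifold.
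\begin{enumerate}
\item\label{it:stein1} The manifold $X-\pt$ has a smoothing that is built from handles of index at most two.
\item\label{it:stein2} There is an orientation-preserving homeomorphism from $X-\pt$ to a Stein surface.
\end{enumerate}
\end{theorem}

\noindent The Kirby--Siebenmann invariant of $X$ may be nonzero, and its intersection form may be any unimodular form. So Stein surfaces whose end is homeomorphic to $S^3\times\R$ obey neither Rokhlin's theorem nor Donaldson's \cite{Donaldson}. By contrast, the only compact Stein domain with boundary $S^3$ is the ball \cite{EliashbergFilling}. The construction is elementary. For the $E_8$-manifold, each stage after the first adds two $1$-handles and two $2$-handles; see Example \ref{ex:E8}.

\begin{corollary}\label{cor:ends}
\begin{enumerate}
\item\label{it:ends1} Every $K3$ surface has a Stein open subset homeomorphic to the punctured $E_8$-manifold.
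\item\label{it:ends2} Every closed, connected, oriented $3$-manifold $Y$ bounds a compact topological $4$-manifold with nonzero Kirby--Siebenmann invariant whose interior is homeomorphic to a Stein surface. Thus the nonstandard stable class of smoothings of $Y\times\R$ occurs on the end of a Stein surface.
\end{enumerate}
\end{corollary}

For the second question there is a smooth obstruction.

\begin{theorem}\label{thm:onehandles}
Let $M$ be the complement of a nonempty finite set in a closed simply connected topological $4$-manifold. Suppose that $M$ is not homeomorphic to $\R^4$. Then $M$ has a smoothing with the following properties.
\begin{enumerate}
\item\label{it:one1} Some compact subset lies in no compact smooth codimension-zero submanifold with $b_1=0$.
\item\label{it:one2} Every handle decomposition has infinitely many $1$-handles.
\end{enumerate}
If $M$ has one end, the smoothing can be chosen to admit a Stein structure.
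\end{theorem}

\noindent For example, the standard $\CP^2-\pt$ needs only a $0$-handle and a $2$-handle, while an exotic copy of it cannot even be exhausted by simply connected compact smooth submanifolds. The same obstruction applies to the Casson handles used in \cite{EHL}.

\begin{theorem}\label{thm:casson}
Let $\CH$ be a Casson handle with an infinite positive chain or an infinite negative chain. Then every compact smooth codimension-zero submanifold of $\CH$ that contains a neighborhood of the attaching circle has $b_1>0$. In particular, $\CH$ cannot be built on its attaching region using only finitely many $1$-handles.
\end{theorem}

We do not know whether Theorem \ref{thm:onehandles} holds for $\R^4$, and Remark \ref{rem:R4} explains where the method stops. Our results do not address the closed case of Problem 4.18.

\subsection{Background and context}

The closest earlier results are the following.

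\begin{enumerate}
\item Building on work of Eliashberg \cite{EliashbergStein}, Gompf \cite{GompfStein} proved that an oriented open $4$-manifold is homeomorphic to a Stein surface if and only if it is homeomorphic to the interior of a possibly infinite handlebody with handles of index at most two. This leaves the problem of deciding which manifolds have such a structure. If $X$ is not smoothable, no finite handlebody has interior $X-\pt$. Neither does a finite handlebody whose $2$-handles have been replaced by Casson handles.

\item Freedman \cite{Freedman} and Quinn \cite{Quinn} showed that $X-\pt$ is always smoothable, following Freedman's construction of a fake $S^3\times\R$ \cite{FreedmanFake}. These results do not control the indices of the handles.

\item The smoothings of a collared end $Y\times\R$ fall into two stable classes. In \cite{GompfConvex}, Gompf shows that the standard class arises from topologically pseudoconvex embeddings of $Y$ in complex surfaces, and suggests that the other class does not. Corollary \ref{cor:ends} shows that Stein ends realize the other class. We do not claim that our ends are bounded by topologically pseudoconvex $3$-manifolds.

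\item Taylor \cite{Taylor} proved that certain large exotic $\R^4$'s require infinitely many $3$-handles. The doubling argument in Proposition \ref{prop:tau} is modeled on his. We apply it to the complement of a compact piece rather than to the piece itself. Gompf \cite{GompfProper} has a result in the same spirit for surfaces: the singular points of certain almost-smooth surfaces require infinitely many local minima.

\item Funar and Gadgil \cite{FunarGadgil} studied when an open manifold is \emph{geometrically simply connected}, meaning that it has a handle decomposition without $1$-handles. In high dimensions they show that this depends only on the proper homotopy type. In dimension four they obtain a weaker conclusion. By Theorem \ref{thm:onehandles}, the property is not even a homeomorphism invariant in dimension four.

\item Infinite diagrams without $3$-handles are known for various exotic $\R^4$'s and exotic open $2$-handles \cite{BizacaGompf, Gadgil, EHL, Eli}.
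\end{enumerate}

\subsection{Overview of proof strategy}

Write $X$ as the union of a smooth compact $2$-handlebody $W$ and a contractible topological manifold, glued along a homology sphere $Y$. We want to kill $\pi_1(Y)$ at infinity without changing the homology. The usual plus construction adds $2$- and $3$-handles to $W$. We pass instead to an open subset of $W$.

The group $\pi_1(Y)$ is perfect and is normally generated by meridians of the cores of the $2$-handles. Casson's finger moves \cite{Casson} therefore make the complement of the cores simply connected. The key observation is that $W$ can be rebuilt from a neighborhood of the resulting immersed disks by attaching only $2$-handles. The complement of the new cores again has fundamental group $\pi_1(Y)$, so the step can be repeated forever. The union of the neighborhoods has a cellular complement in $X$.

For Theorem \ref{thm:onehandles}, we also replace one well-chosen $2$-handle by a positive Casson handle. Every compact subset then misses a disk bounded by an iterated Whitehead double with $\tau=1$. If a large compact submanifold had $b_1=0$, its complement in $W$ would have $b_2=0$, and that knot would be rationally slice.

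\subsection{Organization}

Section \ref{sec:background} collects background on open $4$-manifolds. Section \ref{sec:thinning} contains the main construction. Section \ref{sec:HF} gives the Heegaard Floer obstruction, and Section \ref{sec:Whitehead} builds the manifolds to which it applies. The results stated above are proved in Section \ref{sec:proofs}.

All manifolds are oriented. Homology has integer coefficients unless we say otherwise.

\section{Noncompact $4$-manifold background}\label{sec:background}

\subsection{Handles and exhaustions}

A handle decomposition of a smooth open manifold $M$ is given by a proper Morse function $f\colon M\to[0,\infty)$. We call $M$ an \emph{open $2$-handlebody} if $f$ can be chosen with all indices at most two. Equivalently, $M$ has a compact exhaustion $C_0\subset C_1\subset\cdots$ such that $C_0$ and all the cobordisms $C_{n+1}-\Int C_n$ are built from handles of index at most two. Such a manifold is the interior of a possibly infinite handlebody with the same bound on the indices; see \cite[Section 2]{GompfGenera}.

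\begin{lemma}\label{lem:finite}
Let $M$ be a connected smooth open manifold with $b_1(M)=0$. If $M$ has a handle decomposition with finitely many $1$-handles, then every compact subset of $M$ lies in a compact smooth codimension-zero submanifold with $b_1=0$.
\end{lemma}

\begin{proof}
Write $M_t=f^{-1}[0,t]$. Choose a regular value $s$ such that $M_s$ contains the given set and all critical points of index one. For every regular value $t>s$, the map $H_1(M_s;\Q)\to H_1(M_t;\Q)$ is onto. Its domain is finite dimensional and $b_1(M)=0$, so it is zero when $t$ is large.
\end{proof}

\subsection{Casson handles and Stein surfaces}

We use the conventions of \cite[Section 2]{EHL}. Thus $\CH^+$ is the Casson handle with one positive double point at each stage, and $T_n^+$ is the union of its first $n$ stages. A Casson handle has an infinite positive (or negative) chain if its signed tree contains a ray from the root with all signs positive (or negative).

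Every Casson handle has a standard smooth embedding in a $2$-handle, respecting the attaching regions. One with an infinite positive chain embeds in $\CH^+$ in the same way \cite[Section 2]{GompfGenera}. Freedman \cite{Freedman} proved that every Casson handle is homeomorphic to an open $2$-handle, relative to its attaching region.

\begin{theorem}[Gompf]\label{thm:gompf}
Let $M$ be an open $2$-handlebody.
\begin{enumerate}
\item\label{it:gompf1} {\rm\cite{GompfStein}} Replacing the $2$-handles of $M$ by suitable Casson handles gives a Stein surface $S$. In particular, there is an orientation-preserving homeomorphism from $S$ to $M$, and there is a smooth embedding $S\hookrightarrow M$ inducing an isomorphism on homology.
\item\label{it:gompf2} {\rm\cite{GompfOpen}} If $M$ is an open subset of a complex surface, then that surface has a Stein open subset homeomorphic to $M$.
\end{enumerate}
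\end{theorem}

For a knot $K$ with framing $t$, let $\Wh(K,t)$ be its positively clasped Whitehead double. Let $\Wh^n(K,t)$ be the result of applying $n-1$ further untwisted positive doublings. We omit $t$ when $t=0$. We write $X_0(K)$ for the $0$-trace of a knot $K\subset S^3$.

The next fact goes back to Casson \cite{Casson}; see also \cite{BizacaGompf} and \cite[Lemma 2.1]{EHL}.

\begin{lemma}\label{lem:doubling}
Let $h$ be a $2$-handle with cocore $D$, and let $T_n^+\subset h$ be standardly embedded. Up to a collar, the complement of $T_n^+$ is a tubular neighborhood of a disk $\Wh^n(D)\subset h$. The boundary of this disk is $\Wh^n(\partial D,t)$, where $t$ is the framing induced by $D$. The next stage of $\CH^+$ is attached along a meridian of $\Wh^n(D)$.
\end{lemma}

\subsection{Cellular sets}

A compact set $\Lambda$ in a $4$-manifold $X$ is \emph{cellular} if it is the intersection of a sequence of topological $4$-balls, each contained in the interior of the previous one. In that case $X-\Lambda$ is homeomorphic to $X-\pt$.

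The cellularity criterion in dimension four is due to Freedman \cite{Freedman} and Repov\v{s} \cite{Repovs}. It says that a continuum $\Lambda$ in the interior of a topological $4$-manifold is cellular if every neighborhood $O$ of $\Lambda$ contains a neighborhood $O'$ such that $O'\to O$ is null-homotopic and every loop in $O'-\Lambda$ is null-homotopic in $O-\Lambda$. We use it in the following form.

\begin{lemma}\label{lem:cellular}
Let $V_1\supset V_2\supset\cdots$ be compact codimension-zero submanifolds of a topological $4$-manifold without boundary, with $V_{n+1}\subset\Int V_n$. Set $\Lambda=\bigcap V_n$. Suppose that for all $n$:
\begin{enumerate}
\item $V_n$ is homotopy equivalent to a wedge of $2$-spheres;
\item the map $H_2(V_{n+1})\to H_2(V_n)$ is zero;
\item $V_n-\Lambda$ is simply connected.
\end{enumerate}
Then $\Lambda$ is cellular.
\end{lemma}

\begin{proof}
The $V_n$ form a neighborhood basis of $\Lambda$. By (1), (2) and the Hurewicz theorem, each inclusion $V_{n+1}\to V_n$ is null-homotopic. The condition on loops follows from (3).
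\end{proof}

\subsection{Closed simply connected $4$-manifolds}\label{subsec:closed}

Let $W$ be the trace of a framed link in $S^3$ with unimodular linking matrix. Its boundary $Y$ is an integral homology sphere, so $Y$ bounds a compact contractible topological manifold $\Delta$. By Freedman's classification \cite{Freedman, FreedmanQuinn}, every closed simply connected topological $4$-manifold has the form
\[
X=W\cup_Y\Delta .
\]
The oriented homeomorphism type of $X$ is determined by the linking matrix and the Rokhlin invariant of $Y$. Neither of these changes if we tie a local knot with Arf invariant zero into a component of the link.

\section{Thinning a handlebody}\label{sec:thinning}

In this section, $W$ is a compact simply connected smooth $4$-manifold built from handles of index at most two. We allow $1$-handles. We assume that $Y=\partial W$ is an integral homology sphere.

\subsection{A key lemma}

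We need two standard properties of finger moves \cite[Lecture I]{Casson}; see also \cite[Chapter 1]{FreedmanQuinn}. Let $A$ be a properly immersed surface in a $4$-manifold $E$. Let $\alpha$ be an embedded arc that meets $A$ only at its endpoints. A finger move along $\alpha$ gives a surface $A'$ with two new double points.
\begin{enumerate}
\item[(F1)] The group $\pi_1(E-A')$ is the quotient of $\pi_1(E-A)$ by the relation $[m,m']=1$. Here $m$ and $m'$ are the meridians of $A$ at the ends of $\alpha$, joined along $\alpha$.
\item[(F2)] The two new double points have an embedded Whitney disk near $\alpha$. Attaching a $2$-handle with this core to a regular neighborhood of $A'$ gives a regular neighborhood of $A\cup\alpha$.
\end{enumerate}

\begin{definition}
A \emph{base} is a compact connected smooth codimension-zero submanifold $C\subset\Int W$, with connected boundary, such that
\begin{enumerate}
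\item $W$ is obtained from $C$ by attaching $2$-handles and then a collar, and
\item the exterior $W-\Int C$ is simply connected.
\end{enumerate}
\end{definition}

The union $C_0$ of the $0$- and $1$-handles of $W$, pushed into the interior, is a base. Indeed, it is a regular neighborhood of a graph, so its exterior has the same fundamental group as $W$.

\begin{lemma}\label{lem:step}
Every base $C$ lies in the interior of a base $C'$ such that:
\begin{enumerate}
\item\label{it:step1} $C'$ is obtained from $C$ by attaching $1$- and $2$-handles;
\item\label{it:step2} the map $\pi_1(\partial C)\to\pi_1(C'-\Int C)$ is trivial;
\item\label{it:step3} the map $H_2(C')\to H_2(W)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=W-\Int C$, and let $A\subset E$ be the union of the cores of the $2$-handles. The closed complement of a regular neighborhood $\nu(C\cup A)$ is a collar $Y\times[0,1]$, with $Y\times 1=\partial W$. Hence
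\[
G:=\pi_1(E-A)\cong\pi_1(Y).
\]
Since $E$ is simply connected, $G$ is generated by the set $\mathcal M$ of all conjugates of meridians of $A$. The quotient of $G$ by the relations $[m,m']=1$, for $m,m'\in\mathcal M$, is therefore abelian. It is trivial because $H_1(Y)=0$. As $G$ is finitely generated, finitely many of these commutators
\[
[m_1,m_1'],\ \dots,\ [m_k,m_k']
\]
already normally generate $G$.

Up to simultaneous conjugation, each pair $(m_i,m_i')$ consists of the boundaries of two cocore disks, joined by an arc in $Y\times0$. Use distinct parallel cocores, and choose the arcs to be embedded and disjoint. Push the interior of each arc slightly into $Y\times[0,1]$, and extend its ends radially through the cocores to $A$. This gives disjoint arcs $\alpha_1,\dots,\alpha_k$. Let $A'$ be the result of finger moves along them, and set
\[
C'=\nu(C\cup A').
\]

We first check that $C'$ is a base. Its exterior is homotopy equivalent to $E-A'$, which is simply connected by (F1). By (F2), attaching $k$ $2$-handles to $C'$ gives
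\[
\nu(C\cup A\cup\alpha_1\cup\dots\cup\alpha_k).
\]
This is $\nu(C\cup A)$ with $k$ $1$-handles attached. Each of these $1$-handles was pushed off an arc in $Y\times0$, and the disk swept out by the push is the core of a $2$-handle that cancels it. So after attaching $2k$ $2$-handles to $C'$, we reach a submanifold isotopic to $\nu(C\cup A)$. Its complement is a collar of $Y$.

Next, $C'$ is obtained from $C$ by attaching the original $2$-handles with $2k$ plumbings, and each plumbing contributes one $1$-handle \cite[Section 6.1]{GompfStipsicz}. This proves \eqref{it:step1}. It also shows that $C'$ and $\partial C'$ are connected, so $C'$ is a base.

Since $E$ is simply connected, the attaching circles $\partial A$ normally generate $\pi_1(\partial C)$. Each of them bounds an immersed disk of $A'$. This proves \eqref{it:step2}.

Finally, $C\cup A'$ is obtained from $C\cup A$ by identifying $2k$ pairs of points, and this does not change $H_2$. The resulting map $C\cup A\to C\cup A'\subset W$ is homotopic to the inclusion, which is a homotopy equivalence. This proves \eqref{it:step3}.
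\end{proof}

\subsection{The limit}

Starting from $C_0$, apply Lemma \ref{lem:step} repeatedly to obtain bases $C_0\subset C_1\subset C_2\subset\cdots$. We call the open subset
\[
W_\infty=\bigcup_{n\geq0}C_n\ \subset\ \Int W
\]
a \emph{thinning} of $W$. It is an open $2$-handlebody by Lemma \ref{lem:step}\eqref{it:step1}. The inclusion $W_\infty\to W$ is an isomorphism on $H_2$ by Lemma \ref{lem:step}\eqref{it:step3}.

\begin{theorem}\label{thm:thinning}
Let $X=W\cup_Y\Delta$, where $\Delta$ is a compact contractible topological $4$-manifold. Then $X-W_\infty$ is cellular in $X$. Consequently, $W_\infty$ is homeomorphic to $X-\pt$, preserving orientation.
\end{theorem}

\begin{proof}
For $n\geq1$, set $V_n=X-\Int C_n$. The intersection of the $V_n$ is $\Lambda=X-W_\infty$. We verify the three hypotheses of Lemma \ref{lem:cellular}.

Turning the exterior of $C_n$ upside down shows that $V_n$ is obtained from $\Delta$ by attaching $2$-handles. Hence $V_n$ is homotopy equivalent to a wedge of $2$-spheres.

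For $m>n$, the cobordism $C_m-\Int C_n$ is built on $\partial C_m$ from handles of index at least two. Its fundamental group is therefore generated by loops in $\partial C_m$. These loops die in $C_{m+1}-\Int C_m$ by Lemma \ref{lem:step}\eqref{it:step2}. It follows that
\[
V_n-\Lambda=\bigcup_{m>n}\,(C_m-\Int C_n)
\]
is simply connected.

In the same way, $\pi_1(C_n)$ is generated by loops in $\partial C_n$. So $\pi_1(C_n)\to\pi_1(C_{n+1})$ is trivial, and $H^1(C_{n+1})\to H^1(C_n)$ is zero. The map $H_2(C_n)\to H_2(X)$ is onto and $X$ is simply connected, so $H^2(X)\to H^2(C_n)$ is injective. Duality and the exact sequence of the pair now give isomorphisms
\[
H_2(V_n)\cong H^2(X,C_n)\cong H^1(C_n).
\]
They are natural with respect to the inclusions, so $H_2(V_{n+1})\to H_2(V_n)$ is zero.
\end{proof}

\begin{remark}
Replacing the $2$-handles of $W$ by Casson handles also gives an open $2$-handlebody inside $W$, but it is homeomorphic to $\Int W$. The difference is that each stage of a Casson handle is inserted locally. The fingers in a thinning keep running around essential loops of $Y$, at every stage.
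\end{remark}

\begin{example}\label{ex:E8}
Suppose that $Y$ is the Poincar\'e homology sphere, with either orientation. Then $G=\pi_1(Y)$ is a perfect central extension of the simple group $A_5$ by $\Z/2$, so every noncentral element normally generates $G$. The set $\mathcal M$ generates $G$, and $A_5$ is not abelian, so some commutator of two elements of $\mathcal M$ is noncentral. Thus one finger move suffices at every step. For $n\geq 1$, the manifold $C_{n+1}$ is then obtained from $C_n$ by attaching two $1$-handles and two $2$-handles.

Taking $W$ to be the $E_8$-plumbing gives the punctured $E_8$-manifold. Taking $W$ to be the $+1$-trace of the right-handed trefoil gives the punctured nonsmoothable homotopy $\CP^2$.
\end{example}

\section{The Heegaard Floer obstruction}\label{sec:HF}

We use three facts about the Ozsv\'ath--Szab\'o invariant $\tau$. First, it is additive under connected sum, changes sign under mirroring, and equals $1$ on the right-handed trefoil \cite{OS}. Second, it vanishes on every knot that bounds a smooth disk in a rational homology ball with boundary $S^3$. This follows from \cite[Theorem 1.1]{OS}, applied with both orientations. Third, Hedden \cite{Hedden} proved that $\tau(\Wh(K,t))=1$ whenever $t<2\tau(K)$. By induction,
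\begin{equation}\label{eq:hedden}
t<2\tau(K)\quad\Longrightarrow\quad \tau(\Wh^n(K,t))=1\ \text{ for all } n\geq1.
\end{equation}

\begin{proposition}\label{prop:tau}
Let $N$ be a compact smooth $4$-manifold with $b_2(N)=0$ and arbitrary boundary. If $X_0(J)$ embeds smoothly in $N$, then $\tau(J)=0$.
\end{proposition}

\begin{proof}
We may assume that $N$ is connected and has nonempty boundary. Let $Z$ be its double. With rational coefficients, there is an exact sequence
\[
H_2(N)\to H_2(Z)\to H_2(Z,N)\cong H_2(N,\partial N)\cong H^2(N),
\]
so $b_2(Z)=0$.

Surgery on a circle of infinite order in $H_1(Z)$ lowers $b_1$ by one and raises the Euler characteristic by two. It therefore preserves $b_2$. By general position, the circle can be chosen to miss the $0$-handle of $X_0(J)$ and the core of its $2$-handle. After finitely many such surgeries we obtain a rational homology $4$-sphere. Deleting the interior of the $0$-handle shows that $J$ or its mirror bounds a disk in a rational homology ball.
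\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $W$ be a compact smooth $4$-manifold whose boundary $Y$ is a homology sphere. Let $P\subset\Int W$ be a compact smooth codimension-zero submanifold such that $b_1(P)=0$ and $H_2(P;\Q)\to H_2(W;\Q)$ is onto. Let $J$ be a knot contained in a $3$-ball $B\subset Y$. If $J$ bounds a smooth disk in $W-P$, then $\tau(J)=0$.
\end{proposition}

\begin{proof}
We use rational coefficients. Let $N=W-\Int P$. In the exact sequence
\[
H^1(P)\to H^2(W,P)\to H^2(W)\to H^2(P),
\]
the first group vanishes and the last map is injective. Hence
\[
H_2(N,Y)\cong H^2(N,\partial P)\cong H^2(W,P)=0.
\]
Since $H_2(Y)=0$, we conclude that $b_2(N)=0$.

A thin collar on $B$, together with a tubular neighborhood of the disk, is a trace of the mirror of $J$ embedded in $N$. Its framing is zero because the intersection form of $N$ vanishes. Now apply Proposition \ref{prop:tau}.
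\end{proof}

\section{Whitehead doubles}\label{sec:Whitehead}

To apply Proposition \ref{prop:obstruction}, we need a $2$-handle whose cocore is bounded by a local knot. We obtain one by turning a link trace upside down.

\begin{lemma}\label{lem:local}
Let $X$ be a closed simply connected topological $4$-manifold with $b_2(X)>0$. Then $X=W\cup_Y\Delta$ as in Theorem \ref{thm:thinning}, where the handle decomposition of $W$ has a $2$-handle whose cocore $D$ satisfies:
\begin{enumerate}
\item the knot $K=\partial D$ lies in a $3$-ball in $Y$;
\item the framing $t$ of $K$ induced by $D$ satisfies $t<2\tau(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with the trace $W_L$ of a nonempty framed link $L$, as in Section \ref{subsec:closed}. Deleting the interior of the $0$-handle leaves a cobordism. Turned upside down, it consists of $Y\times I$ and dual $2$-handles. The cocores of the dual handles are the cores of the original ones, and their boundaries form the link $L\subset S^3$.

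Now delete a neighborhood of a vertical arc from $Y$ to $S^3$ that misses the $2$-handles, and call the result $W$. It is diffeomorphic to $W_L$, since we have removed a $4$-ball meeting the boundary in a $3$-ball. On the other hand,
\[
W=(Y^\circ\times I)\cup(\text{dual $2$-handles}),
\]
where $Y^\circ$ is the complement of an open ball in $Y$. The $3$-manifold $Y^\circ$ has a handle decomposition with indices at most two, and hence so does $Y^\circ\times I$. This gives the required handle decomposition of $W$. The cocores of the dual handles have their boundaries in the punctured $S^3$, which is a $3$-ball in $\partial W$.

Let $D$ be one of these cocores. Tie $2r$ trefoils into the corresponding component of $L$, choosing them to be right-handed in the orientation of $\partial W$. This changes neither $X$ nor $t$, and it raises $\tau(K)$ by $2r$. Take $r$ large.
\end{proof}

\begin{proposition}\label{prop:plus}
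Let $X$, $W$ and $D$ be as in Lemma \ref{lem:local}. There is an open $2$-handlebody $W_\infty^+\subset\Int W$, homeomorphic to $X-\pt$, such that:
\begin{enumerate}
\item\label{it:plus1} the map $H_2(W_\infty^+)\to H_2(W)$ is an isomorphism;
\item\label{it:plus2} if $P\subset W_\infty^+$ is a compact smooth codimension-zero submanifold and $H_2(P;\Q)\to H_2(W;\Q)$ is onto, then $b_1(P)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h=D^2\times D$ be a thin tubular neighborhood of $D$, regarded as a $2$-handle with cocore $D$. We carry out the thinning of Section \ref{sec:thinning} away from $h$.

At the first step, $h$ meets the cores $A$ in one small disk, and it meets the collar $Y\times[0,1]$ in $\nu(K)\times[0,1]$. Choose the parallel cocores and the arcs in the proof of Lemma \ref{lem:step} to miss $h$. This is possible because an arc in $Y$ can be homotoped off $\nu(K)$. Then the fingers and all the new $2$-handles miss $h$, and the part of $h$ outside $C_1$ is still vertical in the collar. We can therefore make the same choice at every later step. As a result,
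\[
C_n\cap h=D^2\times D_n \qquad (n\geq 1),
\]
where $D_1\subset D_2\subset\cdots$ are concentric subdisks of $D$. In particular, $W_\infty\cap h$ is an open $2$-handle.

Let $W_\infty^+$ be obtained from $W_\infty$ by replacing this open $2$-handle with a standardly embedded copy of $\CH^+$. By Freedman's theorem and Theorem \ref{thm:thinning}, it is homeomorphic to $X-\pt$. The replacement does not change homology, which gives \eqref{it:plus1}.

After adding collars, $W_\infty^+$ is exhausted by the manifolds
\[
C_n^+=\overline{C_n-h}\ \cup\ T_n^+ .
\]
Here $C_1^+$ is obtained from $C_1$ by adding one positive self-plumbing to a $2$-handle. The manifold $C_{n+1}^+$ is obtained from $C_n^+$ by attaching the handles of $C_{n+1}-\Int C_n$ and one more stage of $\CH^+$. Thus $W_\infty^+$ is an open $2$-handlebody.

Finally, let $P$ be as in \eqref{it:plus2}. It lies in some $C_n^+$, so it misses the disk $\Wh^n(D)$ of Lemma \ref{lem:doubling}. The boundary of this disk is $\Wh^n(K,t)$. That knot lies in a $3$-ball in $Y$, and it has $\tau=1$ by \eqref{eq:hedden}. Proposition \ref{prop:obstruction} shows that $b_1(P)>0$.
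\end{proof}

\section{Proofs of Theorem \ref{thm:stein}, Corollary \ref{cor:ends}, Theorem \ref{thm:onehandles}, and Theorem \ref{thm:casson}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
Write $X=W\cup_Y\Delta$ as in Section \ref{subsec:closed}. A thinning $W_\infty$ is an open $2$-handlebody, and it is homeomorphic to $X-\pt$ by Theorem \ref{thm:thinning}. This proves \eqref{it:stein1}. Item \eqref{it:stein2} follows from Theorem \ref{thm:gompf}\eqref{it:gompf1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ends}]
\eqref{it:ends1} The negative definite $E_8$-plumbing embeds smoothly in every $K3$ surface \cite{GompfStipsicz}. A thinning of it is an open subset, and Theorem \ref{thm:gompf}\eqref{it:gompf2} applies.

\eqref{it:ends2} Let $W_Y$ be a link trace with boundary $Y$. Let $X$ be the $E_8$-manifold, and let $W_\infty$ be a thinning homeomorphic to $X-\pt$. Form the end-sum of $\Int W_Y$ and $W_\infty$, using rays that cross each level of the exhaustions once and miss the handles. The result is an open $2$-handlebody, exhausted by the boundary sums $W_Y\natural C_n$.

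Topologically, $W_\infty$ is $\R^4\# X$. Since its end is simply connected, the choice of ray in it does not affect the end-sum \cite{CalcutGompf}. The end-sum is therefore homeomorphic to the interior of $W_Y\# X$. This compact manifold has boundary $Y$ and nonzero Kirby--Siebenmann invariant. Its interior is homeomorphic to a Stein surface by Theorem \ref{thm:gompf}\eqref{it:gompf1}. The smoothing of the end is not stably isotopic to the product smoothing, for otherwise the Kirby--Siebenmann invariant would vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onehandles}]
By Lemma \ref{lem:finite}, item \eqref{it:one1} implies item \eqref{it:one2}. Let $M$ be the complement of $k\geq1$ points in $X$.

Suppose first that $b_2(X)>0$. Apply Theorem \ref{thm:gompf}\eqref{it:gompf1} to the manifold $W_\infty^+$ of Proposition \ref{prop:plus}. We obtain a Stein surface $S$ homeomorphic to $X-\pt$, with smooth embeddings
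\[
S\subset W_\infty^+\subset W
\]
that induce isomorphisms on $H_2$. Delete $k-1$ points from $S$ to get a smoothing of $M$, and choose a compact subset of $M$ that carries $H_2(W)$. By Proposition \ref{prop:plus}\eqref{it:plus2}, every compact smooth codimension-zero submanifold containing this subset has $b_1>0$. When $k=1$, the smoothing is $S$ itself, so it is Stein.

Now suppose that $b_2(X)=0$. Then $X$ is homeomorphic to $S^4$, and $k\geq2$ by hypothesis. Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil. It is topologically slice, so $X_0(J)$ embeds smoothly in some smoothing $R$ of $\R^4$; see \cite[Section 9.4]{GompfStipsicz}.

Turn the $2$-handle of $X_0(J)$ upside down, so that it is attached along the meridian of $J$ to a collar of $S^3_0(J)$. Inside it take a standard unbranched Casson handle, with all double points of the sign that gives positive clasps in the boundary of the $0$-handle. By Lemma \ref{lem:doubling} or its mirror image, removing the collar and the first $n$ stages leaves a submanifold
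\[
V_n\cong X_0(\Wh^n(J)).
\]
Let $\Lambda=\bigcap V_n$. The maps $H_2(V_{n+1})\to H_2(V_n)$ vanish, because the Whitehead pattern has winding number zero. The manifold $V_n-\Lambda$ is a collar of $S^3_0(\Wh^n(J))$ with a Casson handle attached along a meridian, so it is simply connected. By Lemma \ref{lem:cellular}, $\Lambda$ is cellular. Thus $R-\Lambda$ is homeomorphic to the twice punctured $4$-sphere.

Fix a closed bicollar of $\partial X_0(J)$ in $R-\Lambda$, and delete $k-2$ points outside it to get a smoothing of $M$. Suppose that $P\subset M$ is a compact smooth codimension-zero submanifold that contains the bicollar and has $b_1(P)=0$. Set $N=X_0(J)-\Int P$. Identify the one-point compactification of $R$ with $S^4$. Then the interior of $N$ is a union of components of $S^4-P$. Alexander duality gives
\[
H_2(S^4-P;\Q)\cong H^1(P;\Q)=0,
\]
so $b_2(N)=0$. Since $P$ is compact and misses $\Lambda$, the manifold $N$ contains $V_n$ for large $n$. But $\tau(\Wh^n(J))=1$ by \eqref{eq:hedden}, which contradicts Proposition \ref{prop:tau}.
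\end{proof}

\begin{remark}
When $b_2(X)>0$, the proof applies to every manifold obtained from $W_\infty^+$ by replacing $2$-handles with Casson handles. Gompf's results on the genus function \cite{GompfGenera} show that these include infinitely many diffeomorphism types of Stein surfaces. All of them require infinitely many $1$-handles.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:casson}]
Reversing the orientation if necessary, we may assume that $\CH$ has an infinite positive chain. Take $W$ and $D$ from Lemma \ref{lem:local}, say for $X=\CP^2$. Let $h$ be a tubular neighborhood of $D$, and set $W_0=\overline{W-h}$. Embed $\CH\subset\CH^+\subset h$, respecting the attaching regions.

Suppose that $P_0\subset\CH$ is a compact smooth codimension-zero submanifold with $b_1(P_0)=0$ that contains a neighborhood of the attaching circle $c$. We may assume that $P_0$ is connected. After pushing the rest of $P_0$ into the interior, we may also assume that it meets the attaching region in a closed tubular neighborhood of $c$. Let $P=W_0\cup P_0$.

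We use rational coefficients. By the Mayer--Vietoris sequence,
\[
H_1(P)\cong H_1(W_0)/\langle c\rangle\cong H_1(W)=0.
\]
Since $c$ is null-homologous in $P_0$, the map $H_2(P,W_0)\to H_2(W,W_0)$ is onto. Comparing the exact sequences of the two pairs shows that $H_2(P)\to H_2(W)$ is onto. Finally, $P_0$ is compact, so $P$ misses $\Wh^n(D)$ for large $n$. After pushing $P$ off $\partial W$, this contradicts Proposition \ref{prop:obstruction} and \eqref{eq:hedden}.

The last assertion of the theorem follows from the proof of Lemma \ref{lem:finite}, applied to an exhaustion that starts from a collar on a tubular neighborhood of $c$.
\end{proof}

\begin{remark}\label{rem:R4}
The proof of Theorem \ref{thm:onehandles} places a knot with $\tau\neq0$ beyond an end of the manifold. It uses either a homology class or a second end to make room for this knot. If an exotic $\R^4$ lies in a homology ball $W$, as every slice $\R^4$ does, then any local knot that bounds a disk in $W$ already has $\tau=0$. So Proposition \ref{prop:obstruction} gives no information. We therefore do not know whether the slice $\R^4$'s of \cite{EHL} require $1$-handles, although by Theorem \ref{thm:casson} the Casson handles $\CH^+$ and $\CH^*$ used to build them do.
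\end{remark}

\end{document}
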